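\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\mathbb{K}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\git}{/\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{introquest}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
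\numberwithin{equation}{section}

\begin{document}

\title{Log discrepancies of reductive quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braun, Greb, Langlois and Moraga showed that reductive quotients of klt type singularities are of klt type. We prove a quantitative form of this theorem. A reductive quotient of an $\eps$-lc affine variety is of $\delta$-lc type, where $\delta>0$ depends only on $\eps$, on the relative dimension of the quotient map, and on the number of components of the stabilizers. The stabilizers enter through an integer $m$, which is $1$ when they are connected. For arbitrary actions on smooth varieties we obtain the optimal bound $2/m$ for the log discrepancies of exceptional divisors. In the singular case we obtain the optimal bound $\eps/m$ under two conditions on the action, and we show that this bound fails if either one is dropped. As a consequence, the good moduli space of a smooth Artin stack with connected stabilizers has a small modification with terminal Gorenstein singularities.
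\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Quotients by reductive groups are the local models for a large part of moduli theory, so it is important to know how singular they can be. In characteristic zero, Boutot~\cite{Bou87} showed that they preserve rational singularities. Schoutens~\cite{Sch05} showed that they preserve klt singularities if the quotient is $\qq$-Gorenstein. Braun, Greb, Langlois and Moraga removed this assumption: if an affine variety $X$ is \emph{of klt type}, meaning that $(X,B)$ is klt for some boundary $B$, then so is $X\git G$ \cite[Thm.~1]{BGLM24}. Zhuang~\cite{Zhu24} extended their theorem to pure morphisms. Takagi and Yamaguchi~\cite{TY23} treated pairs and adjoint ideals, and Ajit and Apsley~\cite{AA26} recently proved Zhuang's theorem by reduction modulo $p$.

These results say that the log discrepancies of the quotient are positive, but they give no lower bound. Such a bound is what boundedness theorems like \cite{Bir21} require. For finite groups it is supplied by the Hurwitz formula. In this article we prove lower bounds for all reductive groups.

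\subsection{Quotients of $\eps$-lc singularities}

Let $0<\eps\le 1$. We say that an affine variety $Y$ is \emph{of $\eps$-lc type} if there is a klt pair $(Y,\Delta)$ whose log discrepancies satisfy $a_E(Y,\Delta)\geq\eps$ for all exceptional prime divisors $E$ over $Y$. A variety $Y$ of klt type has a distinguished small modification, its \emph{anticanonical model}
\[
Y^-:=\Proj_Y\bigoplus_{k\geq 0}\oo_Y(-kK_Y),
\]
which equals $Y$ if $K_Y$ is $\qq$-Cartier. It is $\eps$-lc exactly when $Y$ is of $\eps$-lc type (Lemma~\ref{lem:model}). Group actions on $Y$ lift to $Y^-$.

The role played by the order of a finite group is taken over by the following invariant. For a linear algebraic group $H$, let $m(H)$ be the least integer $m$ such that every connected component of $H$ contains an element of order at most $m$. The \emph{stabilizer index} of a $G$-variety $X$ is
\[
m(G,X):=\max_{x\in X}m(G_x).
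\]
It is $1$ if and only if all stabilizers are connected. If $e$ is the largest order of an element in one of the finite groups $\pi_0(G_x)$, then $e\le m(G,X)\le e^2$ (Lemma~\ref{lem:index}). Our main result is the following.

\begin{introthm}\label{thm:main}
For every integer $c\geq 0$ and every $0<\eps\le1$ there is a number $\delta(c,\eps)>0$ with the following property. Let a reductive group $G$ act faithfully on an affine variety $X$ of $\eps$-lc type, and set
\[
m=m(G,X^-),\qquad c=\dim X-\dim X\git G-\rk G.
\]
Then $X\git G$ is of $\delta(c,\eps/m)$-lc type.
\end{introthm}

Every affine variety of klt type is of $\eps$-lc type for some $\eps$, so this contains \cite[Thm.~1]{BGLM24}. As in that theorem, the boundary on $X$ need not be invariant. Once $c$ and $m$ are fixed, the bound does not depend on the group or on the dimensions of $X$ and $X\git G$. It has to depend on $m$ (Example~\ref{ex:sharp}), and $m$ has to be measured on $X^-$ rather than on $X$ (Example~\ref{ex:model}).

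\subsection{Optimal bounds}

For two large classes of actions we determine the best bound.

\begin{introthm}\label{thm:linear}
Let a reductive group $G$ act on an affine variety $X$ of klt type. Set $Y=X\git G$ and $m=m(G,X^-)$. Assume that
\begin{enumerate}
\item[(i)] the general stabilizer is finite and $\dim Y=\dim X-\dim G$, and
\item[(ii)] the general point of each prime divisor of $X$ has reductive stabilizer.
\end{enumerate}
Then for every prime divisor $E$ over $Y$ there is a prime divisor $F$ over $X$, whose center dominates the center of $E$, such that
\[
a_E(Y^-)\ \geq\ \frac{a_F(X^-)}{m}.
\]
In particular, if $X$ is of $\eps$-lc type, then $Y$ is of $(\eps/m)$-lc type.
\end{introthm}

Condition (ii) holds if the stabilizers are finite in codimension one, and it always holds if $G^0$ is a torus. When $X$ is smooth, no condition on the action is needed and the bound improves.

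\begin{introthm}\label{thm:smooth}
Let a reductive group $G$ act on a smooth affine variety $X$. Set $Y=X\git G$ and $m=m(G,X)$. Then
\[
a_E(Y^-)\ \geq\ \frac 2m
\]
for every exceptional prime divisor $E$ over $Y$, and $K_{Y^-}$ has Cartier index at most $m$ at every point. In particular, $Y^-$ is canonical if $m\le 2$, and it is terminal and Gorenstein if all stabilizers are connected.
\end{introthm}

The inequalities in Theorems~\ref{thm:linear} and~\ref{thm:smooth} are sharp for every $m$, already for $G=\Gm$ (Example~\ref{ex:sharp}).

\subsection{Failure of the linear bound in general}

One would like the bound $\eps/m$ to hold for all actions. In particular, one would like quotients of canonical singularities with connected stabilizers to be canonical. This is false, and neither condition in Theorem~\ref{thm:linear} can be omitted.

\begin{introthm}\label{thm:counter}
\leavevmode
\begin{enumerate}
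\item For all integers $q\geq1$ and $c\geq 2$ there is a $(1/q)$-lc affine variety of dimension $c+3$ with a faithful $\Gm$-action such that all stabilizers are connected and the quotient is a klt surface having a log discrepancy smaller than $2(q^2+q)^{1-2^{c-1}}$.
\item There is a canonical Gorenstein affine fivefold with a $\mathrm{PGL}_2$-action such that all stabilizers are connected, the general orbit is free and closed, and the quotient is the non-canonical surface singularity $\frac14(1,1)$.
\end{enumerate}
\end{introthm}

Thus $\delta(c,1)$ necessarily decays at least doubly exponentially in $c$. Moreover, a polynomial bound in $\eps$ would have exponent at least $2^c-2$.

\subsection{Good moduli spaces and projective quotients}

Theorem~\ref{thm:smooth} sharpens the klt statement for moduli spaces in \cite[Thm.~5]{BGLM24}.

\begin{introcor}\label{cor:stacks}
Let $\mathcal X$ be an irreducible smooth algebraic stack of finite type with affine diagonal and with a quasi-projective good moduli space $M$. Assume that $m(H)\le m$ for all stabilizers $H$ of $\mathcal X$. Then $a_E(M^-)\geq 2/m$ for every exceptional prime divisor $E$ over $M$. If all stabilizers are connected, then $M^-$ is terminal and Gorenstein, and $M$ is smooth in codimension two.
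\end{introcor}

The unit group of a finite-dimensional algebra is connected. So the last assumption holds for stacks of modules or sheaves.

Projective good quotients of open subsets of representations are of Fano type by \cite[Thm.~6]{BGLM24} and \cite[Cor.~5.3]{GOST15}. We obtain a boundedness statement in which the group and the representation may both vary.

\begin{introcor}\label{cor:bounded}
Fix $d$ and $m$. Consider all reductive groups $G$, all representations $V$ with $m(G,V)\le m$, and all invariant open subsets $U\subseteq V$ having a projective good quotient of dimension $d$. The varieties $U\git G$ form a bounded family.
\end{introcor}

\subsection{Techniques and outline of the paper}

A prime divisor over $X\git G$ gives an arc in $X\git G$. In Section~\ref{sec:arcs} we lift this arc to $X$ with ramification at most $m$. Lifts with some ramification exist by the root stack valuative criterion of Bejleri, Inchiostro and Satriano~\cite{BIS25}. Groechenig, Wyss and Ziegler~\cite{GWZ} describe such lifts by convex subsets of a Bruhat--Tits building. With this picture in mind, we modify a lift in the manner of Langton~\cite{Lan75} until it is extremal. The key point is that log discrepancies are concave along these modifications, so we can bound the ramification without increasing the log discrepancy.

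In Section~\ref{sec:quotient} we show that, under suitable assumptions on the stabilizers, the GIT quotient for the anticanonical polarization is a log Fano fibration over $X\git G$, and we compute its log discrepancies by arcs. For Fano properties of anticanonical quotients in smooth situations, see \cite{Fut87, FRS21}. A Fano fibration over the quotient is also used for tori in \cite[\S3]{BGLM24}.

Theorems~\ref{thm:main}--\ref{thm:smooth} are proved in Section~\ref{sec:proofs}. In Theorem~\ref{thm:linear} the fibration is birational. For Theorem~\ref{thm:main} we first multiply $X$ by two copies of the flag variety. This creates new stabilizers, but by concavity they do not affect the bound for vertical divisors. We then apply the theorem of Birkar and Chen~\cite{BC24} on vertically $\eps$-lc Fano fibrations. Theorem~\ref{thm:smooth} follows from arc lifting and the Frobenius theorem. Section~\ref{sec:examples} contains the examples, and Section~\ref{sec:applications} the proofs of the corollaries.

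\subsection{An open question}

The number $\delta(c,\eps)$ that we obtain is the constant of \cite{BC24} for relative dimension $c$ and parameter $\eps/2$, and we do not make it explicit. Theorem~\ref{thm:main} is the only result here that uses \cite{BC24}. Theorem~\ref{thm:counter} suggests the following.

\begin{introquest}
Can one take $\delta(c,\eps)=\delta_c\,\eps^{2^c}$ for some $\delta_c>0$ depending only on $c$?
\end{introquest}

\section{Preliminaries}

The base field $\kk$ is algebraically closed of characteristic zero. Varieties are irreducible and quasi-projective, and boundaries are effective $\qq$-divisors. An open subset is \emph{big} if its complement has codimension at least two. The letter $G$ denotes a reductive group, possibly disconnected, with identity component $G^0$ and Lie algebra $\g$. We follow \cite{KM98} for singularities of pairs.

\subsection{Anticanonical models and Fano fibrations}

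If $Y$ is of klt type, then $Y^-\to Y$ is a small projective birational morphism, $Y^-$ is klt, and $-K_{Y^-}$ is ample over $Y$. This follows from \cite{BCHM10}; see \cite[Lem.~2.4]{Zhu24}.

Let $(Z,B)$ be klt, let $N\geq2$ be such that $-N(K_Z+B)$ is Cartier and globally generated, and let $H\in|-N(K_Z+B)|$ be general. Then $(Z,B+H)$ is lc by Bertini's theorem. Hence, for all $E$,
\begin{equation}\label{eq:bertini}
a_E(Z,B+\tfrac1NH)\geq \tfrac12\,a_E(Z,B).
\end{equation}

\begin{lemma}\label{lem:model}
Let $Y$ be a normal affine variety.
\begin{enumerate}
\item Let $Z\to Y$ be projective and birational, and let $(Z,B)$ be a klt pair with $-(K_Z+B)$ ample. Then $Y$ is of klt type and $a_E(Y^-)\geq a_E(Z,B)$ for all $E$.
\item $Y$ is of $\eps$-lc type if and only if it is of klt type and $Y^-$ is $\eps$-lc.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(Y,\Delta)$ is klt, then its crepant pull-back to $Y^-$ has an effective $\qq$-Cartier boundary. Thus $a_E(Y^-)\geq a_E(Y,\Delta)$ for all $E$. This gives one implication in (2).

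For (1), fix $E$ and choose $H$ as above, not containing the center of $E$. The klt pair $(Z,B+\frac1NH)$ has $K_Z+B+\frac1NH\sim_\qq0$, so it is the crepant pull-back of a klt pair $(Y,\Delta)$. We have $a_E(Y,\Delta)=a_E(Z,B)$, and (1) follows.

If $Y^-$ is $\eps$-lc, apply this construction to $(Y^-,0)$. On a log resolution of $Y^-$, the crepant pull-back of $\Delta$ is the sum of a divisor with coefficients at most $1-\eps$ and of $\frac1N$ times a smooth divisor transversal to it. By \cite[Cor.~2.31]{KM98}, every exceptional divisor over $Y$ has log discrepancy at least $\eps$.
\end{proof}

We use the following case of the main theorem of \cite{BC24}, which strengthens \cite[Thm.~1.1]{Bir23}. For a contraction $Z\to Y$, a prime divisor over $Z$ is \emph{vertical} if its center does not dominate $Y$.

\begin{theorem}[Birkar--Chen]\label{thm:BC}
For $c\geq0$ and $0<\eps\le 1$ there is $0<\delta_{\rm BC}(c,\eps)\le1$ with the following property. Let $Z\to Y$ be a contraction of relative dimension $c$ with $Z$ of Fano type over $Y$. Let $(Z,\Theta)$ be a klt pair with $K_Z+\Theta\sim_{\qq,Y}0$ and $a_E(Z,\Theta)\geq\eps$ for all vertical $E$. Then the generalized pair $(Y,B_Y+M_Y)$ given by the canonical bundle formula is generalized $\delta_{\rm BC}(c,\eps)$-lc.
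\end{theorem}

We set $\delta(c,\eps):=\delta_{\rm BC}(c,\eps/2)$.

\begin{corollary}\label{cor:BC}
Let $Z\to Y$ be a contraction of relative dimension $c$ with $Y$ affine. Let $(Z,B)$ be a klt pair with $-(K_Z+B)$ ample and $a_E(Z,B)\geq\eps$ for all vertical $E$. Then $Y$ is of $\delta(c,\eps)$-lc type.
\end{corollary}

\begin{proof}
The variety $Y$ is of klt type by the canonical bundle formula; see \cite[Lem.~3.2]{BGLM24}. By \eqref{eq:bertini}, Theorem~\ref{thm:BC} applies to $\Theta=B+\frac1NH$ with $\eps/2$ in place of $\eps$. Pull back $(Y,B_Y+M_Y)$ to a small $\qq$-factorialization of $Y^-$. The boundary is effective and the moduli part is nef on a higher model. So the negativity lemma gives $a_E(Y^-)\geq a_E(Y,B_Y+M_Y)\geq\delta(c,\eps)$ for all $E$.
\end{proof}

\subsection{Valuations and pluricanonical forms}

A valuation of $\kk(X)$ is called \emph{divisorial} if it has the form $v=r\ord_F$, with $F$ a prime divisor on a normal model and $r\in\qq_{\geq0}$. We allow $r=0$. For a nonzero rational $N$-canonical form $\omega$, and for a pair $(X,B)$ on which $v$ has a center, we write
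\[
A_\omega(v):=r\bigl(1+\tfrac1N\ord_F\omega\bigr),\qquad A_{X,B}(v):=r\,a_F(X,B).
\]
The two numbers agree if $\omega$ generates $\oo_X(N(K_X+B))$ at the generic point of the center of $v$.

\begin{lemma}\label{lem:forms}
Let $W$ be a smooth variety, $D\subset W$ a smooth prime divisor, and $\phi\colon W\dashrightarrow X$ a dominant map. Then $v=\ord_D|_{\kk(X)}$ is divisorial. Moreover, $NA_\omega(v)$ is the order along $D$ of $\phi^*\omega$, viewed as a rational section of $\bigl(\Omega_W^{\dim X}(\log D)\bigr)^{\otimes N}$.
\end{lemma}

\begin{proof}
The first claim follows from Abhyankar's inequality and \cite[Lem.~2.45]{KM98}. Suppose that $v=r\ord_F$ with $r>0$, where $F$ lies on a smooth model $X'$. Then $D\dashrightarrow F$ is dominant and separable. For a local equation $z$ of $F$, the form $\phi^*(dz/z)$ has residue $r\neq0$ along $D$. Hence $\phi^*\Omega^1_{X'}(\log F)$ is a subbundle of $\Omega^1_W(\log D)$ at the generic point of $D$, and the formula follows. If $v$ is trivial, then $D$ dominates $X$ and the same argument applies to $\phi^*\Omega^1_X$.
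\end{proof}

We note two consequences. First, $A_\omega$ is compatible with finite field extensions; this is the Hurwitz formula. Second, if $P$ is smooth and $w$ is a divisorial valuation with a center on $X\times P$, then
\begin{equation}\label{eq:projection}
A_{X\times P,B\times P}(w)\geq A_{X,B}(w|_{\kk(X)}).
\end{equation}
Indeed, taking the wedge product with a regular volume form on $P$ cannot lower the order in Lemma~\ref{lem:forms}.

\subsection{The stabilizer index}

Here we collect the facts about disconnected groups that we need.

\begin{lemma}\label{lem:index}
Let $H$ be a linear algebraic group.
\begin{enumerate}
\item If $e$ is the largest order of an element of $\pi_0(H)$, then $e\le m(H)\le e^2$.
\item Let $\sigma\in H$ have finite order and let $S$ be a maximal torus of its centralizer. Then $\sigma S$ contains an element of order at most $m(H)$.
\item For a $G$-variety $X$, the number $m(G,X)$ is finite. It does not change when $\kk$ is replaced by a larger algebraically closed field.
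\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first inequality is clear. A Levi subgroup meets every component of $H$, so for the second we may assume that $H$ is reductive. A component of order $j$ contains an element $g$ normalizing a Borel subgroup of $H^0$ and a maximal torus $T$ in it. Then $z=g^j$ lies in $T$ and commutes with $g$. For $\tau\in T$ we have $(\tau g)^j=\nu(\tau)z$, where $\nu(\tau)=\prod_{i=0}^{j-1}g^i\tau g^{-i}$. Choose $\tau$ with $\tau^j=z^{-1}$. Then $\nu(\tau)^j=z^{-j}$, so $(\tau g)^{j^2}=1$.

(2) Let $C$ be the identity component of the centralizer of $\sigma$. As $\mathrm{Ad}\,\sigma$ is semisimple, the map
\[
H^0\times C\to\sigma H^0,\qquad (h,z)\mapsto h\sigma zh^{-1},
\]
has surjective differential at $(1,1)$, so it is dominant. Embed $H$ in $\GL_\ell$ and let $\chi\colon\GL_\ell\to\Aff^{\ell-1}\times\Gm$ be the characteristic polynomial. The semisimple part of each $z\in C$ is $C$-conjugate into $S$, so $\chi(\sigma C)=\chi(\sigma S)$. This set is closed, because $\sigma S$ is closed in a maximal torus of $\GL_\ell$, on which $\chi$ is finite. Hence $\chi(\sigma H^0)=\chi(\sigma S)$. Semisimple matrices with the same characteristic polynomial have the same order, which proves the claim.

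(3) The stabilizers are the fibres of a group scheme of finite type over $X$. So they have boundedly many components, and finiteness follows from (1). For fixed $m$, the set of scheme points of $X$ whose geometric stabilizer $H$ has $m(H)\le m$ is constructible. To see this, use noetherian induction and spread out the components of a geometric generic stabilizer, together with their closed subschemes $\{h^n=1\}$ for $n\le m$. A constructible set containing all closed points is the whole scheme.
\end{proof}

\section{Lifting arcs with bounded ramification}\label{sec:arcs}

In this section we lift arcs from a quotient, controlling both the ramification and the log discrepancy.

Let $R$ be a henselian discrete valuation ring containing $\kk$, with uniformizer $t$, fraction field $\ff$, and algebraically closed residue field $\kappa$. We fix a coefficient field $\kk\subseteq\kappa\subset R$. The algebraic closure of $\ff$ is $\overline\ff=\bigcup_n\ff(t^{1/n})$. Put $R_n=R[t^{1/n}]$ and $\overline R=\bigcup_nR_n$, and normalize the valuation by $\ord t=1$. Fix compatible powers $t^r$ for $r\in\qq$ and an injective homomorphism $\e\colon\qq/\zz\to\kk^*$. Let $\gamma$ be the $\ff$-automorphism of $\overline\ff$ with $\gamma(t^r)=\e(r)t^r$. The reduction of a point $x\in X(\overline R)$ is denoted by $\bar x\in X(\kappa)$.

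\subsection{Twisted arcs}

\begin{definition}
A \emph{twisted arc} in a $G$-variety $X$ is a pair $(x,\sigma)$, where $x\in X(\overline R)$ and $\sigma\in G(\kappa)$ has finite order, such that $\gamma(x)=\sigma x$.
\end{definition}

In this case $\sigma$ fixes $\bar x$, and if $\sigma$ has order $n$, then $x\in X(R_n)$.

We will use slices in the following way. Let $D$ be a diagonalizable subgroup of a linear algebraic group over $\kappa$, acting by conjugation. By complete reducibility, each $D$-stable subspace of the Lie algebra is the tangent space at $1$ of a $D$-stable smooth locally closed subvariety. Also, suppose that a $\sigma$-equivariant morphism is \'etale at a $\sigma$-fixed point above $\bar x$. Then $x$ lifts uniquely through this point by Hensel's lemma, and by uniqueness the relation $\gamma(x)=\sigma x$ holds for the lift as well.

The next statement is essentially a case of \cite[Thm.~1.1]{BIS25}. We give a direct proof in the form we need, by an argument in the spirit of \cite{MP94}.

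\begin{proposition}\label{prop:exist}
Let $X$ be an affine $G$-variety with quotient $\pi\colon X\to Y$, and let $y\in Y(R)$. Then there is a twisted arc $(x,\sigma)$ with $\pi(x)=y$.
\end{proposition}

\begin{proof}
Assume first that $G=\GL_\ell$, with diagonal torus $T$, and embed $X$ as a closed invariant subvariety of a representation $V$. The fibre of $\pi$ over $y\in Y(\overline\ff)$ contains a unique closed orbit, which is therefore defined over $\ff$. Over a perfect field of cohomological dimension at most one, every homogeneous space of a connected linear group has a rational point \cite[III.2.4]{Ser97}. So there is $z\in X(\ff)$ with $\pi(z)=y$.

For $g\in G(\ff)$ and $a\in\qq^\ell$, let $t^a\in T(\overline\ff)$ be the diagonal matrix with entries $t^{a_i}$, and put
\[
\nu(g,a):=\ord(t^agz)=\min_\chi\bigl(\ord\,(gz)_\chi+\langle\chi,a\rangle\bigr).
\]
Here $\chi$ runs over the weights of $V$. If $\nu(g,a)\geq0$, then $(t^agz,\e(a))$ is the required twisted arc.

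Suppose that $\nu$ takes only negative values. For fixed $g$, maximizing over $a$ is a linear program with integral constant terms, whose matrix belongs to a finite set depending only on $V$. So the maximum is attained, and its denominator is bounded independently of $g$. Hence $\nu$ attains a global maximum $-b<0$, say at $(g,a)$.

Put $u=t^b\cdot t^agz\in V(\overline R)$ and $\sigma=\e(a)$. Then $\bar u\neq0$. For a homogeneous invariant $f$ of positive degree we have $f(u)=t^{b\deg f}f(z)$ and $f(z)\in R$, so $\bar u$ lies in the null cone. Since $\gamma(u)=\e(b)\sigma u$, the element $\sigma$ preserves the line $\kappa\bar u$. By \cite[Thm.~3.4, Cor.~3.5]{Kem78}, the optimal parabolic subgroup of $\bar u$ contains $\sigma$, and each of its maximal tori contains a one-parameter subgroup driving $\bar u$ to $0$. So there is such a one-parameter subgroup $\lambda$ commuting with $\sigma$.

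The centralizer of $\sigma$ in $G(\kappa)$ consists of the matrices $h$ with $h_{ij}=0$ whenever $a_i-a_j\notin\zz$. Choose $h$ in it such that $\lambda'=h\lambda h^{-1}$ maps to $T$. Then $g'=t^{-a}ht^ag$ lies in $G(\ff)$, and the reduction of $t^b\cdot t^ag'z=hu$ has only positive $\lambda'$-weights. Thus $\nu(g',a+r\lambda')>-b$ for small rational $r>0$, a contradiction.

For general $G$, choose an embedding $G\subseteq\GL_\ell$. The affine variety $\widetilde X=\GL_\ell\times_GX$ has quotient $Y$, so it contains a twisted arc $(\tilde x,\sigma)$ over $y$. After translating $\tilde x$ and conjugating $\sigma$ by an element of $\GL_\ell(\kappa)$, the reduction of $\tilde x$ has the form $[1,p]$. Then $\sigma$ lies in $G(\kappa)$ and fixes $p$. Let $M\subseteq\GL_{\ell,\kappa}$ be a $\sigma$-stable slice through $1$ with tangent space complementary to $\g$. The map $M\times X\to\widetilde X$ is $\sigma$-equivariant and \'etale at $(1,p)$. The $X$-component of the lift of $\tilde x$ is the required twisted arc.
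\end{proof}

\subsection{Lowering the order of a twisted arc}

Let $X$ be a locally closed invariant subvariety of a representation $V$. Let $x\in X(\overline R)$, and let $\lambda$ be a one-parameter subgroup of $G_\kappa$ fixing $\bar x$. Decompose $x=\sum_jx_j$ by $\lambda$-weights. Then $\ord x_j>0$ for $j\neq0$, and
\[
J(x,\lambda):=\{r\in\qq\mid \ord x_j+rj\geq0\text{ for all }j\}
\]
is a closed interval in $\qq$ with $0$ in its interior. It has an endpoint, which is rational, unless $\lambda$ fixes $x$.

For $r\in J(x,\lambda)$, the reduction of $\lambda(t^r)x$ is $\bar x+w$, where all $\lambda$-weights of $w$ have sign opposite to that of $r$. We have $w\neq0$ exactly when $r$ is an endpoint. In all cases,
\begin{equation}\label{eq:specialize}
\bar x\in\overline{\lambda(\Gm)\cdot(\bar x+w)}.
\end{equation}
As $\overline X\setminus X$ is closed and invariant, it follows that $\lambda(t^r)x\in X(\overline R)$.

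\begin{proposition}\label{prop:lower}
Let $X\subseteq V$ be as above, let $(x,\sigma)$ be a twisted arc in $X$, and put $\mathcal C=X(\overline R)\cap G^0(\overline\ff)x$. Let $\psi\colon\mathcal C\to\mathbb R_{\geq0}$ be a $G^0(\overline R)$-invariant function. Assume that $r\mapsto\psi(\lambda(t^r)z)$ is concave on $J(z,\lambda)$ for every $z\in\mathcal C$ and every $\lambda$ fixing $\bar z$. Then there is a twisted arc $(x',\sigma')$ such that $x'\in\mathcal C$, $\psi(x')\le\psi(x)$, and $\sigma'$ has order at most $m(G,X)$.
\end{proposition}

\begin{proof}
Among the twisted arcs $(x',\sigma')$ with $x'\in\mathcal C$ and $\psi(x')\le\psi(x)$, choose one for which the orbit of the reduction has maximal dimension, and rename it $(x,\sigma)$. Let $H\subseteq G_\kappa$ be the stabilizer of $\bar x$, let $S$ be a maximal torus of the centralizer of $\sigma$ in $H$, and let $D$ be the diagonalizable group generated by $\sigma$ and $S$.

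Choose a $D$-stable complement $W$ of $\g\cdot\bar x$ in $V_\kappa$. Choose a $D$-stable slice $M\subseteq G^0_\kappa$ through $1$ with tangent space complementary to $\mathrm{Lie}(H)$. The map
\[
M\times W\to V_\kappa,\qquad (h,w)\mapsto h(\bar x+w),
\]
is $D$-equivariant and \'etale at $(1,0)$. So $x=h(\bar x+w)$ with $h\in G^0(\overline R)$, and $(\bar x+w,\sigma)$ is a twisted arc with the same reduction and the same value of $\psi$. We may thus assume that $x\in\bar x+W(\overline R)$.

We claim that $S$ fixes $x$. Otherwise some one-parameter subgroup $\lambda$ of $S$ moves $x$, and $J(x,\lambda)$ is a segment or a ray. A nonnegative concave function on a segment or a ray attains its minimum at an endpoint $r$. Then
\[
\bigl(\lambda(t^r)x,\ \lambda(\e(r))\sigma\bigr)
\]
is a twisted arc with $\psi(\lambda(t^r)x)\le\psi(x)$. Its reduction is $p=\bar x+w$ with $0\neq w\in W$. By \eqref{eq:specialize}, the point $\bar x$ lies in the closure of the curve $\lambda(\Gm)p\subseteq\bar x+W$. By transversality, $\bar x$ is an isolated point of $G\bar x\cap(\bar x+W)$. Hence $p\notin G\bar x$, and so $\dim Gp>\dim G\bar x$. This contradicts maximality and proves the claim.

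By Lemma~\ref{lem:index}, there is $\sigma'\in\sigma S$ of order at most $m(H)\le m(G,X)$. As $S$ fixes $x$, the pair $(x,\sigma')$ is a twisted arc.
\end{proof}

Taking $\psi=0$ and using Proposition~\ref{prop:exist}, we obtain the following.

\begin{corollary}\label{cor:lift}
If $X$ is an affine $G$-variety, then every $R$-point of $X\git G$ lifts to an $R_n$-point of $X$ for some $n\le m(G,X)$. \qed
\end{corollary}

\subsection{Log discrepancies of arcs}

From now on, $R$ is the strict henselization of the local ring of a prime divisor $E$ over some variety $Z$. Thus $\overline\ff$ is an algebraic closure of $\kk(Z)$.

A \emph{chart} is a smooth variety $Y'$ with a smooth prime divisor $E'$, such that $\kk(Y')\subset\overline\ff$ is a finite extension of $\kk(Z)$ and $\overline R\cap\kk(Y')=\oo_{Y',E'}$. Its \emph{index} is the integer $n$ with $\ord=\frac1n\ord_{E'}$ on $\kk(Y')$. Every point of $X(\overline R)$ comes from a morphism $s\colon Y'\to X$ defined on a chart. For a point of $X(R_n)$, we may take a chart of index $n$.

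We call $x\in X(\overline R)$ \emph{generic} if the map
\[
\Phi\colon G^0\times Y'\to X,\qquad (g,y)\mapsto g\,s(y),
\]
is dominant. In this case we define the divisorial valuation
\[
v_x:=\tfrac1n\ord_{G^0\times E'}\big|_{\kk(X)}.
\]
It does not depend on the chart, and it has the following properties.
\begin{itemize}
\item Its center is the smallest closed $G^0$-stable subset of $X$ through which $\bar x$ factors.
\item We have $v_x(f)=\ord f(x)$ for $f\in\kk(X)^G$.
\item We have $v_{hx}=v_x$ for $h\in G^0(\overline R)$, since right translation by $h$ preserves $G^0\times E'$.
\item If $x\in X(R_n)$ and $v_x$ is nontrivial, then $v_x=r\ord_F$ with $r\geq1/n$.
\end{itemize}

\begin{proposition}\label{prop:discrepancy}
Let $(X,B)$ be a klt pair with an action of $G$ preserving $B$, and assume that $X$ has a $G$-linearized ample line bundle. Let $(x,\sigma)$ be a twisted arc with $x$ generic. Then there are $n\le m(G,X)$ and $x'\in X(R_n)\cap G^0(\overline\ff)x$ such that
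\[
A_{X,B}(v_{x'})\le A_{X,B}(v_x).
\]
\end{proposition}

\begin{proof}
Assume first that $X$ is a locally closed invariant subvariety of a representation. All points of $\mathcal C$ are generic. By Proposition~\ref{prop:lower}, it suffices to check the concavity assumption for $\psi(z)=A_{X,B}(v_z)$.

So let $z\in\mathcal C$ and let $\lambda$ fix $\bar z$. After translating $z$ and conjugating $\lambda$ by an element of $G^0(\kappa)$, we may assume that $\lambda$ is defined over $\kk$. Write $v_r=v_{\lambda(t^r)z}$ for $r\in J(z,\lambda)$. Choose $N$ such that $N(K_X+B)$ is Cartier. As $X$ is quasi-affine, there is a global section $\omega$ generating $\oo_X(N(K_X+B))$ at the generic point of the center of $v_0$. By \eqref{eq:specialize}, the center of $v_r$ contains that of $v_0$. Therefore $A_{X,B}(v_r)=A_\omega(v_r)$ for all $r\in J(z,\lambda)$.

Since $z$ is generic, its orbit map $G^0_{\overline\ff}\to X$ avoids $B$ and the singular locus of $X$. Identify $\g^\vee$ with the left-invariant one-forms on $G^0$. Then the pull-back $\theta$ of $\omega$ under the orbit map is an element of
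\[
\kk[G^0]\otimes_\kk\Bigl(\textstyle\bigwedge^{\dim X}\bigl(\g^\vee_{\overline\ff}\oplus\Omega^1_{\overline\ff/\kk}\bigr)\Bigr)^{\otimes N}.
\]
The lattice $\Omega^{\log}=\Omega^1_{Y'}(\log E')\otimes\overline R$ in $\Omega^1_{\overline\ff/\kk}$ is independent of the chart and contains $dt/t$. The lattice $\g^\vee_{\overline R}\oplus\Omega^{\log}$ induces an order function on the space above. Let $\rho_r$ be right translation by $\lambda(t^r)$, regarded as an automorphism of the $\kk$-scheme $G^0_{\overline\ff}$. Lemma~\ref{lem:forms} gives $NA_\omega(v_r)=\ord(\rho_r^*\theta)$.

Grade $\kk[G^0]$ and $\g^\vee$ by the weights of right translation by $\lambda$, and give $\Omega^1_{\overline\ff/\kk}$ weight zero. If $f\in\kk[G^0]$ and $\varphi\in\g^\vee$ have weight $j$, then
\[
\rho_r^*f=t^{rj}f,\qquad \rho_r^*\varphi=t^{rj}\Bigl(\varphi+r\langle\varphi,d\lambda\rangle\frac{dt}t\Bigr).
\]
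The second formula is the transformation rule of the Maurer--Cartan form; note that $\langle\varphi,d\lambda\rangle=0$ unless $j=0$. The substitution $\varphi\mapsto\varphi+r\langle\varphi,d\lambda\rangle\,dt/t$ defines an automorphism of the lattice, so it does not change orders. Writing $\theta=\sum_j\theta_j$ by weights, we obtain
\[
NA_\omega(v_r)=\min_j\,(\ord\theta_j+rj).
\]
This is concave in $r$, as required.

In general, embed $X$ equivariantly in a projective space $\mathbb P(V)$, and let $(\widehat X,\widehat B)$ be the preimage of $(X,B)$ in $V\setminus\{0\}$. The group $G\times\Gm$ acts on $\widehat X$, and its stabilizers are isomorphic to those of $G$ on $X$. Choose a linear form on $V_\kappa$ which is an eigenvector of $\sigma$ and does not vanish at $\bar x$. Let $\hat x$ be the lift of $x$ on which this form equals $1$. Then $(\hat x,(\sigma,\zeta))$ is a twisted arc for some root of unity $\zeta$.

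Let $\hat z\in\widehat X(\overline R)$ be a generic point with image $z$. In a local trivialization $X\times\Gm$ of $\widehat X$ with fibre coordinate $u$, we have $v_{\hat z}(\sum f_iu^i)=\min_iv_z(f_i)$. So $v_z=r\ord_F$ implies $v_{\hat z}=r\ord_{F\times\Gm}$, and the two valuations have the same log discrepancy. Now apply the first case to $\hat x$ and project to $X$.
\end{proof}

\section{Anticanonical quotients of log Fano pairs}\label{sec:quotient}

In this section we construct a log Fano fibration over the affine quotient and express its log discrepancies through arcs.

\begin{definition}
A \emph{log Fano $G$-pair} is a klt pair $(X,B)$ with an action of $G$ preserving $B$, such that $\kk[X]$ is finitely generated, $X\to\Spec\kk[X]$ is projective, and $-(K_X+B)$ is ample. It is \emph{admissible} if the general stabilizer is finite and the general point of each prime divisor has reductive stabilizer.
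\end{definition}

Let $(X,B)$ be an admissible log Fano $G$-pair and let $N$ be sufficiently divisible. The line bundle $L=\oo_X(-N(K_X+B))$ has a natural linearization. We put
\[
Y=\Spec\kk[X]^G,\qquad Z=X^{ss}_L\git G=\Proj\bigoplus_{k\geq0}H^0(X,L^k)^G.
\]

Let $d=\dim X-\dim G$. By Rosenlicht's theorem, this is the transcendence degree of $\kk(X)^G$. Let $\xi$ be the wedge product of the vector fields given by a basis of $\g$. Contraction with $\xi$ identifies the rational top forms on $X$ with $\kk(X)\otimes\Omega^d_{\kk(X)^G/\kk}$; compare \cite{Kno89}. As $G$ is reductive, we may assume that it acts trivially on $(\det\g)^{\otimes N}$. We obtain a bijection $\omega\leftrightarrow\eta$ between invariant rational $N$-canonical forms on $X$ and $N$-canonical forms of the field $\kk(X)^G$.

Suppose that $s\colon Y'\to X$ is a morphism from a smooth $d$-dimensional variety and that $\Phi\colon G^0\times Y'\to X$, $(g,y)\mapsto g\,s(y)$, is dominant. Since $\Phi$ is equivariant, pull-back by $\Phi$ commutes with contraction by $\xi$. Hence
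\begin{equation}\label{eq:haar}
\Phi^*\omega=\vartheta^{\otimes N}\boxtimes s^*\eta,
\end{equation}
where $\vartheta$ is a bi-invariant volume form on $G^0$.

\subsection{Stable points and unstable divisors}

The klt condition determines which points are semistable in codimensions zero and one.

\begin{lemma}\label{lem:stable}
The general point of $X$ is stable with respect to $L$.
\end{lemma}

\begin{proof}
Choose $s\colon Y'\to X$ as above, and let $x$ be the corresponding point of $X$ over an algebraic closure of $\kk(Y')$. The stable locus commutes with field extension, so it suffices to show that $x$ is stable. We use the Hilbert--Mumford criterion for varieties that are projective over an affine base \cite{GHH15}. Let $\lambda$ be a nontrivial one-parameter subgroup such that $\lim_{u\to0}\lambda(u)x$ exists. We have to show that $\lambda(u)$ contracts the fibre $L_x$ to the zero section as $u\to0$.

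After conjugating $\lambda$, translating $x$, and replacing $Y'$ by a generically finite cover, we may assume that $\lambda$ is defined over $\kk$. Choose a smooth locally closed hypersurface $\Sigma\subset G^0$ such that $(g,u)\mapsto g\lambda(u)$ is \'etale on $\Sigma\times\Gm$. After shrinking $Y'$, we get a dominant generically finite morphism
\[
\Psi\colon\Sigma\times Y'\times\Aff^1\to X,\qquad (g,y,u)\mapsto g\lambda(u)s(y).
\]
The restriction $v$ of $\ord_{\{u=0\}}$ to $\kk(X)$ is nontrivial and has a center on $X$.

Let $\omega\neq0$ be an invariant rational $N$-canonical form. The pull-back of $\vartheta$ to $\Sigma\times\Gm$ is $\Gm$-invariant, so it has a simple pole along $u=0$. By \eqref{eq:haar} and Lemma~\ref{lem:forms}, we have $A_\omega(v)=0$. Write $\omega=f^{-1}\omega_0$, where $\omega_0$ generates $L^{-1}$ at the generic point of the center of $v$. Then
\[
v(f)=NA_{\omega_0}(v)=NA_{X,B}(v)>0.
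\]
So for the invariant rational section $\tau=\omega^{-1}$ of $L$, the pull-back $\Psi^*\tau$ vanishes along $u=0$. Since $\tau(g\lambda(u)x)=g\lambda(u)\tau(x)$ and $\tau(x)$ spans $L_x$, this is the required statement.
\end{proof}

\begin{lemma}\label{lem:unstable}
If a prime divisor $F\subset X$ meets $X^{ss}_L$, then its general point has finite stabilizer.
\end{lemma}

\begin{proof}
Suppose that the stabilizers along $F$ are infinite. Then $F$ is a component of the locus of points with infinite stabilizer, so it is $G^0$-stable. Let $x\in F$ be general and let $H=G_x^0$. This is a nontrivial connected reductive group. It acts trivially on $T_xF/\g x$, which is a tangent space of a Rosenlicht quotient of $F$. It also acts trivially on $\det(\g x)=\det\g\otimes\det\mathrm{Lie}(H)^\vee$.

Let $\chi$ be the character of $H$ on $T_xX/T_xF$. If $\chi$ were trivial, complete reducibility would give $T_xX=\g x+(T_xX)^H$. The fixed locus $X^H$ is smooth at $x$ with tangent space $(T_xX)^H$, so $G^0\cdot X^H$ would be dense in $X$. This is impossible, as the general stabilizer is finite. Thus $\chi$ is nontrivial.

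Let $b<1$ be the coefficient of $F$ in $B$. Then $H$ acts on $L_x$ by $\chi^{N(1-b)}$, which has infinite order. So all invariant sections of positive powers of $L$ vanish along $F$.
\end{proof}

\subsection{The boundary on the quotient}

\begin{proposition}\label{prop:quotient}
The morphism $Z\to Y$ is a contraction, and $\dim Z=\dim X-\dim G$. There is a boundary $B_Z$ with the following properties.
\begin{enumerate}
\item The pair $(Z,B_Z)$ is klt and $-(K_Z+B_Z)$ is ample.
\item Let $E$ be a prime divisor over $Z$, let $R$ be the strict henselization of its local ring, and let $x\in X^{ss}_L(\overline R)$ lift the natural $R$-point of $Z$. Then $x$ is generic and $a_E(Z,B_Z)=A_{X,B}(v_x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The variety $Z$ is normal and projective over $Y$. By Lemma~\ref{lem:stable}, the general fibre of $X^{ss}_L\to Z$ is a single orbit with finite stabilizers. So $\kk(Z)=\kk(X)^G$ and $\dim Z=d$. A regular function on $Z$ is an invariant rational function on $X$ that is integral over $\kk[X]$. As $X$ is normal, it lies in $\kk[X]^G$. Hence $Z\to Y$ is a contraction.

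We may assume that $\bigoplus_kH^0(X,L^k)^G$ is generated in degree one over $\kk[Y]$. For $0\neq\tau\in H^0(X,L)^G$, consider the affine open set $X_\tau=\{\tau\neq0\}$ and its quotient $Z_\tau\subseteq Z$. Let $\eta_\tau$ be the form corresponding to $\omega_\tau=\tau^{-1}$. The ratios $\eta_\tau/\eta_{\tau'}=\tau'/\tau$ are units on $Z_\tau\cap Z_{\tau'}$. So we can define a $\qq$-divisor $B_Z$ by
\[
B_Z|_{Z_\tau}=-\tfrac1N\operatorname{div}(\eta_\tau).
\]
Then $\eta_\tau$ generates $\oo_Z(N(K_Z+B_Z))$ on $Z_\tau$, and $\oo_Z(-N(K_Z+B_Z))\cong\oo_Z(1)$ is ample.

For (2), choose $\tau$ with $x\in X_\tau(\overline R)$, and represent $x$ by a morphism $s\colon Y'\to X_\tau$ on a chart of index $n$. The map $Y'\to Z$ is dominant and generically finite. So $\Phi$ is generically finite, and it is dominant for dimension reasons. By \eqref{eq:haar} and the Hurwitz formula,
\[
A_{X,B}(v_x)=A_{\omega_\tau}(v_x)=A_{s^*\eta_\tau}(\tfrac1n\ord_{E'})=A_{\eta_\tau}(\ord_E)=a_E(Z,B_Z).
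\]
A lift $x$ always exists by Proposition~\ref{prop:exist}, applied to $X_\tau\to Z_\tau$. As $v_x$ is nontrivial, all log discrepancies of $(Z,B_Z)$ are positive.

It remains to prove that $B_Z$ is effective. Let $E$ be a prime divisor on $Z$. Since $X^{ss}_L\to Z$ is surjective, its preimage has a divisorial component $F$ dominating $E$, and $F$ is $G^0$-stable. By Lemma~\ref{lem:unstable}, a general point $p\in F$ has finite stabilizer. Choose a smooth $d$-dimensional locally closed subvariety $Y'\subseteq X^{ss}_L$ through $p$, transversal to the orbit. After shrinking $Y'$, the map $\Phi$ is \'etale and $\Phi^*F=G^0\times E'$ for a smooth prime divisor $E'$ dominating $E$. So $(Y',E')$ can be viewed as a chart, of some index $n$, and it defines a lift $x$ with $v_x=\frac1n\ord_F$. By (2), we get $a_E(Z,B_Z)=\frac1n a_F(X,B)\le1$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

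We treat singular varieties first and smooth varieties afterwards.

\subsection{Actions on varieties of klt type}

If $X$ is an affine $G$-variety of klt type, then $(X^-,0)$ is a log Fano $G$-pair and $\kk[X^-]=\kk[X]$.

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
The map $X^-\to X$ is an isomorphism in codimension one, so $(X^-,0)$ is admissible. Let $(Z,B_Z)$ be given by Proposition~\ref{prop:quotient}. By (i), the contraction $Z\to Y$ is birational.

Let $E$ be a prime divisor over $Y$. Apply Corollary~\ref{cor:lift} over an affine open set $Z_\tau$ meeting the center of $E$. We get a semistable lift $x\in X^-(R_n)$ with $n\le m$. The valuation $v_x$ restricts to $\ord_E$ on $\kk(Y)$. Hence $v_x=r\ord_F$ with $r\geq1/m$, where the center of $F$ dominates that of $E$. Lemma~\ref{lem:model} and Proposition~\ref{prop:quotient} give
\[
a_E(Y^-)\geq a_E(Z,B_Z)=r\,a_F(X^-)\geq\frac{a_F(X^-)}m .
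\]
The last assertion follows from Lemma~\ref{lem:model}(2).
\end{proof}

Theorem~\ref{thm:main} is the case $(X^-,0)$ of the following statement.

\begin{theorem}\label{thm:general}
Let $(X,B)$ be a log Fano $G$-pair with faithful action, and let $0<\eps\le1$. Set
\[
Y=\Spec\kk[X]^G,\qquad m=m(G,X),\qquad c=\dim X-\dim Y-\rk G.
\]
Assume that $a_F(X,B)\geq\eps$ for every prime divisor $F$ over $X$ whose center does not dominate $Y$. Then $Y$ is of $\delta(c,\eps/m)$-lc type.
\end{theorem}

\begin{proof}
Let $\mathcal B$ be the variety of Borel subgroups of $G^0$, on which $G$ acts by conjugation, and let $P=\mathcal B\times\mathcal B$. Then $(X\times P,B\times P)$ is a log Fano $G$-pair with the same ring of invariants.

We claim that it is admissible. By the Bruhat decomposition, $P$ has finitely many $G^0$-orbits. The stabilizer of a point in the open orbit is a maximal torus $T$. So the $G^0$-stabilizers on $X\times P$ above this orbit are diagonalizable. The general one is trivial, as $T$ acts faithfully on $X$. The stabilizer of a point in an orbit of codimension one is conjugate to $T\ltimes U_\alpha$, for a root subgroup $U_\alpha\cong\mathbb G_a$. Since $U_\alpha$ acts nontrivially on $X$, its general stabilizer is trivial. So the general stabilizer of $T\ltimes U_\alpha$ on $X$ embeds in $T$ and is diagonalizable. This proves the claim.

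Let $(Z,B_Z)\to Y$ be given by Proposition~\ref{prop:quotient} for $X\times P$. Since $\dim P=\dim G-\rk G$, its relative dimension is $c$. Let $E$ be a vertical prime divisor over $Z$. By Proposition~\ref{prop:exist}, its $R$-point lifts to a twisted arc $(\tilde x,\sigma)$ in the semistable locus of $X\times P$. Let $(x,\sigma)$ be the projection to $X$. Then $x$ is generic and $v_x$ is the restriction of $v_{\tilde x}$.

Apply Proposition~\ref{prop:discrepancy} to $(x,\sigma)$ on $X$. We get a point $x'\in X(R_n)\cap G^0(\overline\ff)x$ with $n\le m$. Using Proposition~\ref{prop:quotient}(2) and \eqref{eq:projection}, we find
\[
a_E(Z,B_Z)=A_{X\times P,B\times P}(v_{\tilde x})\geq A_{X,B}(v_x)\geq A_{X,B}(v_{x'}).
\]
Invariant functions take the same values at $x$ and $x'$. So $v_{x'}$ agrees with $\ord_E$ on $\kk(Y)$, and this restriction is nontrivial because $E$ is vertical. Thus $v_{x'}=r\ord_F$ with $r\geq1/m$, and the center of $F$ does not dominate $Y$. We conclude that $a_E(Z,B_Z)\geq\eps/m$ for all vertical $E$. Corollary~\ref{cor:BC} finishes the proof.
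\end{proof}

\subsection{Actions on smooth varieties}

The next proposition is formulated so that it also applies to projective quotients.

\begin{proposition}\label{prop:smooth}
Let $X$ be a smooth affine $G$-variety with $m(G,X)\le m$. Let $U$ be a normal affine variety with $K_U$ $\qq$-Cartier. Assume that a big open subset $U_0\subseteq U$ is the good quotient of an invariant open subset $X_0\subseteq X$. Then $K_U$ has Cartier index at most $m$ at every point, and $a_E(U)\geq2/m$ for every exceptional prime divisor $E$ over $U$.
\end{proposition}

\begin{proof}
Let $d=\dim U$, which we may assume to be at least two. Let $E$ be an exceptional divisor with center $C\subset U$. Shrinking $U_0$ and $X_0$, we may assume that $U_0$ is smooth and disjoint from $C$.

Following an idea of \cite{Zhu24}, we remove from $X$ the divisorial components of $X\setminus X_0$. As $X$ is smooth, it remains affine, and $X_0$ becomes big. Then
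\[
\kk[X]^G=\kk[X_0]^G=\kk[U_0]=\kk[U].
\]
So $U$ is the quotient of $X$. The quotient map $\pi$ satisfies $\pi^{-1}(C)\subseteq X\setminus X_0$, and therefore
\begin{equation}\label{eq:codim}
\operatorname{codim}_X\pi^{-1}(C)\geq2 .
\end{equation}
The pull-back of $\omega_{U_0}$ to $X_0$ extends to a $G$-linearized line bundle $\mathcal M$ on $X$, and pull-back of forms extends to a map $\iota\colon\mathcal M\to\Omega^d_X$. Choose $N$ such that $NK_U$ is Cartier. Then $\mathcal M^N\cong\pi^*\oo_U(NK_U)$ equivariantly.

We bound the index by Kempf's descent argument. Let $Gp$ be a closed orbit. The group $G_p$ acts on the fibre of $\mathcal M$ by a character of some finite order $j$. This character factors through $\pi_0(G_p)$, so $j\le m$ by Lemma~\ref{lem:index}(1). The bundle $\mathcal M^j$ has a nowhere vanishing invariant section on $Gp$, which extends to an invariant section on $X$ by reductivity. The image of its zero locus is closed and misses $\pi(p)$. So it descends to a section of $\omega_{U_0}^j$ without zeros near $\pi(p)$. Hence $jK_U$ is Cartier at $\pi(p)$.

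By Corollary~\ref{cor:lift}, there are a chart $(Y',E')$ for $E$, of index $n\le m$, and a $U$-morphism $s\colon Y'\to X$. Let $y\in E'$ be a general point and put $p=s(y)$. Let $\alpha$ be the image under $\iota$ of a generator of $\mathcal M$ near $p$, and let $\eta$ generate $\oo_U(NK_U)$ near $\pi(p)$. Over the smooth locus of $U$, the forms $\alpha^{\otimes N}$ and $\pi^*\eta$ agree up to a unit of $\oo_{X,p}$. Since $\pi\circ s$ is dominant, we may pull this relation back to $Y'$. The Hurwitz formula gives
\[
n\,a_E(U)=1+\ord_{E'}(s^*\alpha).
\]
The form $\alpha$ is regular, so it suffices to show that $s^*\alpha$ vanishes at $y$.

Suppose that it does not. Generically, $\alpha$ is a multiple of $df_1\wedge\dots\wedge df_d$ with $f_i\in\kk[U]$. So $\alpha$ is decomposable at every point, and it is nonzero at $p$. Near $p$, its kernel is therefore an involutive subbundle of $T_X$ of corank $d$, which annihilates $\kk[U]$. By the formal Frobenius theorem, the functions in $\widehat\oo_{X,p}$ annihilated by this subbundle form a ring $\kk[[u_1,\dots,u_d]]$, where the $u_i$ are part of a coordinate system and $\alpha(p)$ is a multiple of $du_1\wedge\dots\wedge du_d$. As $s^*\alpha$ is nonzero at $y$, the map
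\[
s^*\colon\kk[[u_1,\dots,u_d]]\to\widehat\oo_{Y',y}
\]
is an isomorphism. Let $h$ be the preimage of an equation of $E'$. Each function on $U$ that vanishes on $C$ also vanishes on $E'$, so it is divisible by the non-unit $h$ in $\widehat\oo_{X,p}$. Thus $\pi^{-1}(C)$ has codimension one at $p$, contradicting \eqref{eq:codim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
The variety $Y$ is of klt type by \cite[Thm.~1]{BGLM24}, so $Y^-$ is defined. Since $Y^-\to Y$ is small, each affine open set $U\subseteq Y^-$ has a big open subset that is isomorphic to an open subset of $Y$. So Proposition~\ref{prop:smooth} applies to $U$. For the Gorenstein property when $m=1$, note that klt singularities are Cohen--Macaulay.
\end{proof}

\section{Examples and optimality}\label{sec:examples}

In this section we show that the bounds are sharp and the hypotheses are needed. We write $S_n=\frac1n(1,1)$ for the quotient of $\Aff^2$ by the scalar action of $\mu_n$. The exceptional divisor of the blow-up of its vertex has log discrepancy $2/n$, and $S_n$ is $\min\{1,2/n\}$-lc.

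\begin{example}\label{ex:sharp}
Let $X=S_k\times\Aff^1$. Let $\Gm$ act with weight $1$ on the binary forms of degree $k$, which generate $\kk[S_k]$, and with weight $-m$ on the coordinate of $\Aff^1$. The stabilizers are $1$, $\mu_m$ and $\Gm$, so the stabilizer index is $m$. The quotient is $S_{km}$. For $k=1$ this gives equality in Theorem~\ref{thm:smooth}. For $k\geq2$ it shows that the bound $\eps/m$ in Theorem~\ref{thm:linear} is attained for $\eps=2/k$ and every $m$.
\end{example}

\begin{example}\label{ex:model}
Let $n\geq2$, and let $X$ be the quotient of $\Aff^4$ by $\Gm$ acting with weights $(1,1,-n,-1)$. Its coordinate ring is generated by $x_1x_4$, $x_2x_4$ and the monomials $x_1^ix_2^{n-i}x_3$. The anticanonical class has weight $1-n<0$, so $X^-=\{(x_3,x_4)\neq0\}/\Gm$. Its only singularity is the terminal point $\frac1n(1,1,-1)$. Hence $X$ is of $1$-lc type.

Let a second copy of $\Gm$ act by scaling $x_4$. The generators have weights $0$ and $1$, so all stabilizers on $X$ are connected. The quotient is $S_n$. Thus Theorems~\ref{thm:main} and~\ref{thm:linear} fail with $m(G,X)$ in place of $m(G,X^-)$.
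\end{example}

The first construction below is modelled on the toric Fano fibrations with very singular bases studied in \cite{AB14}, combined with the usual Sylvester-type recursion.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
(1) Define $t_1=q$ and $t_{i+1}=t_i(t_i+1)$. Put $a_i=t_i+1$ for $1\le i\le c$, and $a_{c+1}=N=t_{c+1}$. Each $a_i$ divides $N$. The identity $\frac1{t_i}=\frac1{t_i+1}+\frac1{t_{i+1}}$ gives $\sum_i 1/a_i=1/q$. The integer
\[
n=a_2\cdots a_c=N/t_2
\]
is coprime to $t_2=q(q+1)$, hence to $2q$. Also $qn$ divides $N$. Since $t_{i+1}>t_i^2$, we have $n>(q^2+q)^{2^{c-1}-1}$. Choose $j$ with $2qj\equiv-1\pmod n$.

Let $\Gamma$ be the group of diagonal matrices in $\prod_{i=1}^{c+1}\mu_{a_i}$ whose determinant lies in $\mu_{qn}$. The character $\chi=\det^{qj}$ maps $\Gamma$ onto $\mu_n$. Let $\Gamma$ act on $\Aff^{c+1}$ in the standard way and on $\Aff^2$ by the scalar $\chi$, and put
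\[
X=(\Aff^{c+1}\times\Aff^2)/\Gamma .
\]
Since $(\det\cdot\chi^2)^q=1$, the $q$-th power of the standard volume form is invariant. So for the branch divisor $B$, the pair $(X,B)$ is klt and $q(K_X+B)\sim0$. Its log discrepancies are positive multiples of $1/q$. As $X$ is $\qq$-factorial, it is $(1/q)$-lc.

Let $\Gm$ act with weight $N/a_i$ on the coordinate $x_i$ of $\Aff^{c+1}$, and trivially on $\Aff^2$. An element $\zeta\in\mu_N$ acts on $\Aff^{c+1}$ by a matrix in $\prod_i\mu_{a_i}$ with determinant $\zeta^{N/q}\in\mu_q$. This matrix lies in $\Gamma$ and in the kernel of $\chi$. Therefore $G=\Gm/\mu_N\cong\Gm$ acts on $X$. The functions $x_i^{a_i}$ are regular on $X$ and have $G$-weight one. So a point at which one of them is nonzero has trivial stabilizer, and all other points are fixed. Finally, $X\git G=\Aff^2/\chi(\Gamma)=S_n$ has a divisor with log discrepancy $2/n$.

(2) Consider the five-dimensional quadric cone
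\[
Q=\{(v,w,a,b)\in\Aff^2\times\Aff^2\times\Aff^1\times\Aff^1\mid\det(v,w)=ab\}.
\]
The group
\[
\Gamma=\{(s_1,s_2,\zeta)\in\mu_2\times\mu_2\times\mu_4\mid s_1s_2=\zeta^2\}
\]
acts on $Q$ by $(v,w,a,b)\mapsto(s_1v,s_2w,\zeta a,\zeta b)$. It multiplies both the equation of $Q$ and the volume form of $\Aff^6$ by $\zeta^2$. So it preserves the residue form that generates $\omega_Q$. In particular, no nontrivial element fixes a divisor pointwise. Thus $X=Q/\Gamma$ is klt with $K_X\sim0$, and hence canonical and Gorenstein.

The action of $\mathrm{SL}_2$ on $(v,w)$ commutes with $\Gamma$, and $-1$ acts as $(-1,-1,1)\in\Gamma$. So $\mathrm{PGL}_2$ acts on $X$. Since $\kk[Q]^{\mathrm{SL}_2}=\kk[a,b]$, the quotient is $S_4$.

The points with $v=w=0$ are fixed. If $g\in\mathrm{SL}_2$ fixes the image of any other point, then $gv=\pm v$ and $gw=\pm w$, where $v$ or $w$ is nonzero. So the stabilizer in $\mathrm{PGL}_2$ is unipotent, and hence connected. If $ab\neq0$, then $g$ has to act as an element of $\Gamma$ with $\zeta=1$, which forces $g=\pm1$. Such an orbit is closed, as it is the image of a fibre of $Q\to\Spec\kk[a,b]$.
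\end{proof}

The actions in (1) satisfy condition (ii) of Theorem~\ref{thm:linear}, and the action in (2) satisfies condition (i).

\section{Proofs of the applications}\label{sec:applications}

We finish by deducing the two corollaries from the smooth case.

\begin{proof}[Proof of Corollary~\ref{cor:stacks}]
The variety $M$ is of klt type by \cite[Thm.~5]{BGLM24}. By \cite[Thm.~4.12]{AHR20}, it has an \'etale cover by quotients $W\git G$, with $G$ reductive and $W$ a smooth affine variety, over which $\mathcal X$ pulls back to $[W/G]$. The stabilizers of $G$ on $W$ are stabilizers of $\mathcal X$, so $m(G,W)\le m$. Anticanonical models, log discrepancies and Cartier indices are compatible with \'etale base change. Thus the claims about $M^-$ follow from Theorem~\ref{thm:smooth}.

Terminal varieties are smooth in codimension two \cite[Cor.~5.18]{KM98}. The small morphism $M^-\to M$ is an isomorphism outside a subset of codimension at least three in $M$. This gives the last claim.
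\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bounded}]
Let $M=U\git G$. As recalled in the introduction, there is a klt pair $(M,\Delta)$ with $-(K_M+\Delta)$ ample. By \cite{BCHM10}, the map
\[
M\dashrightarrow M':=\Proj\bigoplus_{k\geq0}H^0(M,-kK_M)
\]
is a birational contraction and $-K_{M'}$ is an ample $\qq$-Cartier divisor. A big open subset of $M'$ is isomorphic to an open subset of $M$. So Proposition~\ref{prop:smooth}, with $X=V$, applies to the affine open subsets of $M'$. It shows that $M'$ is $\frac1m$-lc.

For sufficiently divisible $N$, let $H'\in|-NK_{M'}|$ be general and let $H\in|-NK_M|$ be the corresponding divisor. The pairs $(M,\frac1NH)$ and $(M',\frac1NH')$ are defined by the same rational $N$-canonical form, so they have the same log discrepancies. By \eqref{eq:bertini}, these are at least $\frac1{2m}$. Put $\Theta=\frac12\Delta+\frac1{2N}H$. Then $(M,\Theta)$ is $\frac1{4m}$-lc and $-(K_M+\Theta)$ is ample. By \cite[Thm.~1.1]{Bir21}, the $d$-dimensional projective varieties carrying such a boundary form a bounded family.
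\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AA26]{AA26} R.~Ajit and D.~Apsley, \emph{Uniform positivity of the $F$-signature and pure descent of klt singularities}, arXiv:2611.26163.

\bibitem[AB14]{AB14} V.~Alexeev and A.~Borisov, \emph{On the log discrepancies in toric Mori contractions}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[AHR20]{AHR20} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020).

\bibitem[BIS25]{BIS25} D.~Bejleri, G.~Inchiostro and M.~Satriano, \emph{Root stack valuative criterion for good moduli spaces}, arXiv:2507.08642.

\bibitem[Bir21]{Bir21} C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021).

\bibitem[Bir23]{Bir23} C.~Birkar, \emph{Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

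\bibitem[BC24]{BC24} C.~Birkar and B.~Chen, \emph{Singularities on vertical $\epsilon$-log canonical Fano fibrations}, arXiv:2412.09382.

\bibitem[Bou87]{Bou87} J.-F.~Boutot, \emph{Singularit\'es rationnelles et quotients par les groupes r\'eductifs}, Invent. Math. \textbf{88} (1987).

\bibitem[BGLM24]{BGLM24} L.~Braun, D.~Greb, K.~Langlois and J.~Moraga, \emph{Reductive quotients of klt singularities}, Invent. Math. \textbf{237} (2024).

\bibitem[FRS21]{FRS21} H.~Franzen, M.~Reineke and S.~Sabatini, \emph{Fano quiver moduli}, Canad. Math. Bull. \textbf{64} (2021).

\bibitem[Fut87]{Fut87} A.~Futaki, \emph{The Ricci curvature of symplectic quotients of Fano manifolds}, Tohoku Math. J. \textbf{39} (1987).

\bibitem[GOST15]{GOST15} Y.~Gongyo, S.~Okawa, A.~Sannai and S.~Takagi, \emph{Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. \textbf{24} (2015).

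\bibitem[GWZ]{GWZ} M.~Groechenig, D.~Wyss and P.~Ziegler, \emph{Twisted points of quotient stacks, integration and BPS-invariants}, preprint.

\bibitem[GHH15]{GHH15} M.~Gulbrandsen, L.~Halle and K.~Hulek, \emph{A relative Hilbert--Mumford criterion}, Manuscripta Math. \textbf{148} (2015).

\bibitem[Kem78]{Kem78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[Kno89]{Kno89} F.~Knop, \emph{Der kanonische Modul eines Invariantenrings}, J. Algebra \textbf{127} (1989).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Lan75]{Lan75} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. \textbf{101} (1975).

\bibitem[MP94]{MP94} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. \textbf{116} (1994).

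\bibitem[Sch05]{Sch05} H.~Schoutens, \emph{Log-terminal singularities and vanishing theorems via non-standard tight closure}, J. Algebraic Geom. \textbf{14} (2005).

\bibitem[Ser97]{Ser97} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[TY23]{TY23} S.~Takagi and T.~Yamaguchi, \emph{On the behavior of adjoint ideals under pure morphisms}, arXiv:2312.17537.

\bibitem[Zhu24]{Zhu24} Z.~Zhuang, \emph{Direct summands of klt singularities}, with an appendix by S.~Lyu, Invent. Math. \textbf{237} (2024).

\end{thebibliography}

\end{document}
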